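\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\title{\bf Critical fixed points of tensor RG\\ for unitary rational conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct critical fixed points of exact renormalization group (RG) maps for two-dimensional tensor networks. The construction applies to every diagonal unitary rational conformal field theory (CFT), including all the diagonal unitary minimal models, the three-state Potts theory and the WZW models. For each such theory we define a Hilbert-Schmidt tensor $A_*$ and a local polynomial RG map which preserves the partition function without truncation and fixes $A_*$. The torus partition function of $A_*$ is exactly that of the CFT. The linearized map is trace class. Its nonzero eigenvalues, with multiplicities, are $L^{2-\Delta}$, where $L$ is the scale factor and $\Delta$ runs over the scaling dimensions. We then show that the stable manifold of $A_*$ contains tensors of finite bond dimension. Hence each of these CFTs is the scaling limit of a translation-invariant vertex model with finitely many states per bond and real weights.
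\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the tensor network renormalization group (RG) at a critical point. Kennedy and Rychkov \cite{KR1} began the rigorous theory of tensor RG by proving that the high-temperature fixed point is stable. They proposed as the goal of the theory the construction of nontrivial fixed points, for the 2D Ising model and for other universality classes, and this goal is restated in \cite{EKR3}. We construct such fixed points for infinitely many interacting universality classes and compute their linearized spectra. No computer assistance is needed.

Let $V$ be a real separable Hilbert space and let $A\in V^{\otimes4}$ be a four-leg tensor of finite Hilbert-Schmidt (HS) norm. Put a copy of $A$ in each unit square of an $M\times N$ torus, $M,N\ge2$, and contract the legs of neighboring copies. The result is the partition function $Z(A,M\times N)$. An exact RG map with scale factor $L$ is a local rule $A\mapsto\cR(A)$, independent of $M$ and $N$, such that
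\begin{equation}\label{exact}
Z(A,LM\times LN)=Z(\cR(A),M\times N).
\end{equation}
Here ``local'' means that the rule also applies when $A$ varies from site to site, and that each new tensor depends only on nearby old ones.

Suppose that a fixed point $A_*$ describes a conformal field theory (CFT) with central charge $c$ and scaling dimensions $\Delta$. Then it should have no finite-size corrections:
\begin{equation}\label{ZCFT}
Z(A_*,M\times N)=Z_{\rm CFT}(N/M):=\sum_\Delta e^{-2\pi\frac NM(\Delta-\frac c{12})}.
\end{equation}
The natural candidate for $A_*$ is the CFT path integral over a square. Two obstacles stand in the way.
\begin{enumerate}
\item The path integral over a square is singular at the corners. It can be regularized by removing a small disc at each corner \cite{HW,BR1,CCGH}. But then the network computes the partition function of a torus full of holes, and \eqref{ZCFT} holds only in a singular limit.
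\item One needs a map defined on all tensors near $A_*$. These tensors have no conformal symmetry, and the map must remove their short-range correlations. Plain blocking fails to do this even at high temperature \cite{KR1}.
\end{enumerate}

We overcome the first obstacle with an exact identity. Let $H_0,H_1,\dots$ be suitably normalized holes of geometrically decreasing size which approach a corner, and put $E_j=1-H_j$. We prove that inside the path integral
\begin{equation}\label{idea}
1=H_0+E_0H_1+E_0E_1H_2+\cdots .
\end{equation}
Each term contains a hole at which the surface can be cut. Cutting at the $k$th hole costs a factor $C^k$ in HS norm, and the $k$ small factors $E_j$ outweigh this cost.

We overcome the second obstacle by expanding in $\delta=A-A_*$ and letting the boundaries of the blocks move away from the insertions of $\delta$. Where they cannot move away, both adjacent blocks contain at least two insertions. Such terms do not affect the linearized map.

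The construction occupies Section \ref{sec:main}, and the results are stated at its end. Theorem \ref{thm1} gives the fixed point and its spectrum. Theorem \ref{thm2} gives lattice models with finitely many states which flow to it. Section \ref{sec:concl} lists what remains open. We use only five properties of the CFT, and Appendix \ref{app:voa} derives them, for all diagonal unitary rational theories, from published theorems on conformal blocks. Appendix \ref{app:prior} reviews earlier work.

\section{Construction of the fixed point}\label{sec:main}

All tensors are real, and $\|\cdot\|$ is the HS norm. Consider a finite network of HS tensors in which no tensor is contracted with itself. By the Cauchy-Schwarz inequality its contraction converges absolutely, and its norm is at most the product of the norms.

We first describe the continuum input. A \emph{surface} is a compact orientable Riemannian surface $\Sigma$, with no preferred orientation. Its boundary may be empty. It consists of finitely many disjoint arcs called \emph{cuts}, and of the remaining part, called \emph{walls}. Each cut comes with a conformal chart which identifies a neighborhood with $[0,\pi]\times[0,a)$. The cut corresponds to $[0,\pi]\times\{0\}$ and the vertical sides lie on walls. One should think of walls as carrying a conformal boundary condition, and of cuts as tensor legs.

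We assume given a number $c>0$, a real separable Hilbert space $\cH$, and a sequence of dimensions $\Delta\ge0$, repeated with multiplicity, with $\sum e^{-t\Delta}<\infty$ for all $t>0$. Each surface with $n$ cuts has an \emph{amplitude} $\cZ(\Sigma)\in\cH^{\otimes n}$, invariant under isometries which respect the charts. Our assumptions on the amplitudes are as follows.
\begin{itemize}
\item {\bf C1 (gluing):} If $\Sigma$ is obtained by gluing some cuts of $\Sigma_1$ (possibly none) to cuts of $\Sigma_2$ by their charts, then $\cZ(\Sigma)$ is the corresponding contraction of $\cZ(\Sigma_1)$ with $\cZ(\Sigma_2)$.
\item {\bf C2 (Weyl rule):} With $K_g$ the Gauss curvature and $k_g$ the geodesic curvature,
\[
\cZ(\Sigma,e^{2\sigma}g)=\exp\Big(\frac c{24\pi}\Big[\int_\Sigma(|\nabla\sigma|^2+2K_g\sigma)\,dA+2\int_{\partial\Sigma}k_g\sigma\,ds\Big]\Big)\cZ(\Sigma,g).
\]
\item {\bf C3 (small holes):} There is $\beta>0$ with the following property. In a flat region, let $H(p,r)$ be the operation which removes the disc of radius $r$ about $p$, makes its boundary a wall, and multiplies the amplitude by $\beta r^{c/6}$. If $\Sigma$ has no cuts and is flat near distinct interior points $p_1,\dots,p_m$, then
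\[
\cZ(\Sigma;H(p_1,r_1)\cdots H(p_m,r_m))\to\cZ(\Sigma)\quad\text{as }(r_1,\dots,r_m)\to0.
\]
\item {\bf C4 (continuity):} For a surface without cuts, $\cZ(\Sigma,g)$ is continuous in $g$ in the $C^\infty$ topology.
\item {\bf C5 (torus):} The flat $2\pi\times t$ torus has amplitude $\sum_\Delta e^{-t(\Delta-c/12)}$.
\end{itemize}
By Proposition \ref{prop:voa}, these assumptions hold for every diagonal unitary rational CFT.

We extend the notation of C3 linearly to polynomials in disjoint holes. By C2, a Weyl factor which is constant near the holes changes the amplitude with holes by the same factor as the amplitude without them.

Every cut in this section is a directed straight segment which joins two round holes along the line through their centers. We obtain its chart by applying a M\"obius map which makes the two circles concentric, taking the logarithm, and rescaling. This chart is invariant under dilations and under reflection in the cut. In particular, by C1, $\|\cZ(\Sigma)\|^2$ is the amplitude of the surface obtained by gluing $\Sigma$ to its mirror image along all the cuts.

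\subsection{Tile tensors}

We assumed no gluing rule along closed curves. The following inequality takes its place.

\begin{lemma}\label{lem:CS}
Let $\Sigma$ have no cuts. Suppose that disjoint closed geodesics with flat cylindrical collars divide $\Sigma$ into pieces $P_\alpha$, and that each geodesic borders two different pieces. Each piece may carry a polynomial in holes. Let $2P_\alpha$ be $P_\alpha$ glued to its mirror image along these geodesics. Then $\cZ(2P_\alpha)\ge0$ and
\[
|\cZ(\Sigma)|\le\prod_\alpha\cZ(2P_\alpha)^{1/2}.
\]
\end{lemma}

\pf Remove a disc of radius $r$ centered on each geodesic. What remains of the geodesic is a cut. By C1 and Cauchy-Schwarz, the amplitude is bounded in modulus by the product of the norms of the pieces. The squared norm of a piece is the amplitude of $2P_\alpha$ with one disc removed from each of its geodesics. Each geodesic borders two pieces, so the inequality persists when every removed disc, on both sides, is given the factor $\beta r^{c/6}$. Now let $r\to0$ and use C3. \epf

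A \emph{cell} is a unit square of the lattice. A \emph{tile} $\Pi$ is a finite union of cells of the plane or of a torus, glued along their common edges. Cells which share only a corner are not joined there. A tile comes with a set of boundary lattice points, its \emph{vertices}, which includes all its corners. The boundary segments between consecutive vertices are its \emph{sides}, and we direct them rightwards or upwards. Each vertex $v$ has a \emph{size} $s_v\ge1$. For a parameter $0<\eps<1/100$ and $j\ge0$, put
\begin{equation}
a_v=\frac{s_v}{100},\qquad v_j=v+2^{-j}a_v(1,1),\qquad H_j=H(v_j,\eps2^{-j}a_v),\qquad E_j=1-H_j.
\end{equation}
Let $\ell_v=1$ if the direction $(1,1)$ points into $\Pi$ at $v$, and $\ell_v=0$ otherwise.

Given integers $k=(k_v)$, $k_v\ge0$, we form a surface $\Pi_k$ in three steps.
\begin{enumerate}
\item Move each vertex $v$ to $v_{k_v}$, keeping the sides straight. Call the new interior angle $\theta_v$.
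\item Remove the sector of radius $r_v=\eps2^{-k_v}a_v$ at each moved vertex. The circular arcs are walls, and the remaining parts of the sides are cuts.
\item If $\ell_v=1$, insert $E_0\cdots E_{k_v-1}$.
\end{enumerate}
In all tiles used below, the sides at $v$ have length at least $s_v$, the rest of the boundary is at distance at least $s_v/2$ from $v$, and the moved sides do not cross. The sides tilt by less than $0.02$, so $\theta_v/2\pi\ge1/5$.

Let $V_0=\ell_2(\mathbb Z_{\ge0})\otimes\cH\otimes\ell_2(\mathbb Z_{\ge0})$. The \emph{tile tensor} $T(\Pi)$ has one leg in $V_0$ for each side, and the two $\ell_2$ factors record the integers $k_v$ at the ends of that side. It vanishes unless the two sides at each vertex record the same integer. In that case it equals
\begin{equation}\label{tile}
T(\Pi)_k=\prod_v\Big[\big(\beta r_v^{c/6}\tau^{k_v}\big)^{\theta_v/2\pi}\,\tau^{-\ell_vk_v}\Big]\ \cZ(\Pi_k),
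\end{equation}
where $0<\tau<1$ is a second parameter. The powers of $\tau$ share the smallness of the $E_j$ among all the tiles around a vertex.

\begin{proposition}\label{prop:HS}
One can choose $\tau$ and $\eps$, independently of the tile, so that every $T(\Pi)$ is Hilbert-Schmidt.
\end{proposition}

\pf We will show that
\begin{equation}\label{key}
\|\cZ(\Pi_k)\|\le C(\Pi,\eps)\prod_v\big(C_1\,\eta(\eps)^{\ell_v}\big)^{k_v},
\end{equation}
where $C_1$ depends on neither $\Pi$ nor $\eps$, and $\eta(\eps)\to0$ as $\eps\to0$. Given this, choose $\tau$ with $C_1\tau^{1/5}\le1/2$, and then $\eps$ with $\eta(\eps)\le\tau$. Then $\|T(\Pi)_k\|\le C\prod_v2^{-k_v}$, which proves the proposition.

The square of the left side of \eqref{key} is the amplitude of the flat surface $\Sigma$ obtained by doubling $\Pi_k$ along its cuts. We divide $\Sigma$ into pieces. Fix a vertex and drop the subscript $v$. Draw the arcs centered at $v_k$ with radii
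\[
\rho_j=\sqrt2\,a\,(3\cdot2^{-j-1}-2^{-k}),\qquad0\le j\le k.
\]
They double to closed curves on $\Sigma$, and $2\le\rho_j/\rho_{j+1}\le4$. If $\ell=1$, draw also the disc $D_j$ of radius $2^{-j}a/10$ about $v_j$, for each $j<k$, and its mirror image. Since $|v_j-v_k|=\sqrt2a(2^{-j}-2^{-k})$, this disc lies between the arcs of radii $\rho_{j+1}$ and $\rho_j$. Its distance from them and from the sides is at least $2^{-j}a/4$. Doing this at every vertex, we get pieces of four kinds:
\begin{enumerate}
\item[(i)] The outer piece. It depends only on the numbers $2^{-k_v}\in[0,1]$.
\item[(ii)] The $k$ rings at each vertex, with the discs $D_j$ removed. After rescaling by $2^j/a$, ring $j$ depends only on $\ell$, on $2^{j-k}\in[0,1/2]$ and on the directions of the two sides.
\item[(iii)] The innermost annulus at each vertex, which ends on a wall. After rescaling it depends only on $\eps$ and $\theta$.
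\item[(iv)] The $2\ell k$ discs at each vertex, each containing one $E_j$.
\end{enumerate}

Next we make a Weyl transformation. Take $\sigma=-\log|z-v_k|$ near each arc and on the innermost annulus. Near $D_j$, choose $\sigma$ so that $D_j$ becomes one fixed rotationally symmetric disc $D$, with a cylindrical collar and with $\sigma$ constant on its inner half. Elsewhere interpolate, in the rescaled coordinates, continuously in the parameters listed above.

The parameters in (ii) range over a compact set which depends on neither $\Pi$ nor $\eps$. So each ring contributes a uniformly bounded amount to $\int|\nabla\sigma|^2$. On the wall in (iii) we have $\sigma=k\log2-\log(\eps a)$. Therefore the exponent in C2 has modulus at most $C\sum_vk_v+C'(\Pi,\eps)$, with $C$ independent of $\Pi$ and $\eps$.

Now apply Lemma \ref{lem:CS} in the new metric. By C4 and compactness, each ring contributes a factor bounded independently of $\Pi$ and $\eps$, and the pieces (i) and (iii) contribute at most $C(\Pi,\eps)$. Each disc contributes $\eta(\eps)$, where
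\[
\eta(\eps)^2=\cZ\big(2D;(1-H)(1-H')\big).
\]
Here $H,H'$ are holes of radius proportional to $\eps$ at the two poles of the fixed sphere $2D$. By C3 the right side tends to $\cZ(2D)(1-2+1)=0$. This proves \eqref{key}. \epf

We take $C_1$ large enough to cover also the rings of a full plane angle $2\pi$, which occur in the next proof. The parameters $\tau$ and $\eps$ are fixed from now on.

\begin{proposition}\label{prop:glue}
(a) Let the tile $\Pi$ be obtained by gluing tiles along sides. Assume that each glued side belongs to two different tiles, which assign the same sizes to its ends, and that the vertices of $\Pi$ are those vertices which remain on the boundary. Then the contraction of the tile tensors is $T(\Pi)$. If $\Pi$ has no boundary, this means $\cZ(\Pi)$.

(b) Multiply the metric of a tile by $e^{2\sigma}$, where $\sigma$ is constant on a neighborhood of each boundary component that contains its holes and moved sides. Measure the radii of the holes in the new metric. Then $T(\Pi)$ is multiplied by $\exp(\frac c{24\pi}\int|\nabla\sigma|^2)$, and (a) holds for such tiles as well. In particular $T(\Pi)$ is unchanged when $\Pi$ and its sizes are dilated by a common factor.
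\end{proposition}

\pf (a) The contraction forces all the tiles around a vertex to use the same integer $k_v$. Fix these integers. The surfaces then glue by C1. At a boundary vertex of $\Pi$ the numbers $\theta_v$ and $\ell_v$ add up, which reproduces the weight in \eqref{tile}. At an interior vertex they add up to $2\pi$ and $1$. The powers of $\tau$ cancel there, and we are left with the insertion $E_0\cdots E_{k_v-1}H_{k_v}$.

Keep the boundary integers fixed, and sum over $k_v<n$ at each interior vertex. The sum telescopes:
\[
\sum_{k<n}E_0\cdots E_{k-1}H_k=1-E_0\cdots E_{n-1}.
\]
Expand the product of these expressions over the interior vertices. The term without insertions gives $T(\Pi)$. We estimate each other term as in \eqref{key}, using full circles about $v_n$ and a disc as the innermost piece. Its norm is $O((C_1\eta)^n)=O(2^{-n})$. Now let $n\to\infty$.

(b) The cuts are geodesic, and the wall at $v$ has $\int k_g\,ds=-\theta_v$. So the boundary term in C2 gives $\exp(-c\sigma\theta_v/12\pi)$ at $v$. This cancels the change of $r_v^{c\theta_v/12\pi}$ in \eqref{tile}. The proof of (a) used flatness only near the vertices and sides. \epf

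Let $A_0$ be the tensor of a single cell whose four vertices have size $1$. By Proposition \ref{prop:glue}, C2 and C5,
\begin{equation}\label{A0}
Z(A_0,M\times N)=Z_{\rm CFT}(N/M)\qquad(M,N\ge2).
\end{equation}
This removes the first obstacle.

\subsection{Moving the block boundaries}

Fix an odd integer $L>10^4$ and divide the plane into $L\times L$ \emph{blocks}. From now on distances are measured in the sup norm, and the position of a cell is its center. Let $X$ be any set of cells; it will be the set of insertions of $\delta$. Let $X^+$ be the set of cells within distance $3$ of $X$. Call a lattice path \emph{clean} if its distance from $X$ exceeds $4$, so that it does not touch $X^+$.

\begin{lemma}\label{lem:faces}
There is a rule, covariant under translations by $L\mathbb Z^2$, which assigns to $X$ a partition of the cells into \emph{faces} $F_b$, one for each block $b$, with the following properties.
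\begin{enumerate}
\item[F1.] The face $F_b$ is bounded by four lattice paths, called \emph{seams}, which it shares with the faces of the four neighboring blocks. It differs from $b$ only within distance $1100$ of $\partial b$.
\item[F2.] A seam, and whether it is clean, depends only on the points of $X$ within distance $1300$ of the corresponding block side. If there are no such points, the seam is that side.
\item[F3.] If a seam is not clean, then each of the two faces sharing it contains at least two points of $X$.
\end{enumerate}
\end{lemma}

\pf Let $o$ be a block corner. Call $o$ \emph{sparse} if some lattice point $p$ within distance $1000$ of $o$ has distance more than $200$ from $X$. In that case move the corner to the first such $p$, in a fixed ordering of the displacements which starts with $0$. Otherwise call $o$ \emph{dense} and put $p=o$.

Join neighboring points $p,p'$ by a \emph{base path}. It runs parallel to the block side until the middle of that side (rounded down), makes a perpendicular jog, and continues parallel to the side. The base paths divide the plane into provisional faces.

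If an end of a base path is dense, we take that path as the seam. At a dense corner $o$ there is a point of $X$ within distance $200$ of each of the eight points $o+(\pm300,\pm300)$ and $o+(\pm800,\pm800)$. These points of $X$ are distinct, two lie in each quadrant, and the modifications below do not come near them. So F3 holds for the seams at $o$.

Suppose now that both ends are sparse, and let $b,b'$ be the two blocks, with $b$ on the left or below. Let $\gamma^\circ$ be the base path with its first and last $100$ steps deleted. It is at distance at least $100$ from all other base paths. For $j=0,\dots,4$, let $\gamma_j$ be the path from $p$ to $p'$ obtained by transferring from $b'$ to $b$ the cells at distance less than $10j$ from $\gamma^\circ$. The transfers for different seams do not interact. Take as the seam the first clean $\gamma_j$. If none is clean, take $\gamma_2$.

In the last case there is, for each $j$, a point $x_j\in X$ within distance $4$ of $\gamma_j$. Every point of $\gamma_j$ is either at distance exactly $10j$ from $\gamma^\circ$ or within distance $100$ of $p$ or $p'$. Since $X$ stays more than $200$ away from $p$ and $p'$, the distance from $x_j$ to $\gamma^\circ$ lies in $[10j-4,10j+4]$, and for $j\ge1$ the point $x_j$ lies on the side of $b'$. So the $x_j$ are distinct, with $x_0,x_1\in F_b$ and $x_3,x_4\in F_{b'}$. This proves F3. Properties F1 and F2 follow from the construction. \epf

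We make $F_b\setminus X^+$ into a tile as follows. On a clean seam, the vertices are the ends and the turning points. On the rest of the boundary every lattice point is a vertex. A block corner $o$ has size $L$ if the $4L\times4L$ square centered at $o$ contains no point of $X$. All other vertices have size $1$. By F2, the four seams at a vertex of size $L$ are straight and clean.

\subsection{The RG map}

Let $V=V_0\oplus V_1$, where $V_1$ is an infinite-dimensional separable Hilbert space. Let $N(b)$ be the set of cells in the $5\times5$ array of blocks centered at $b$. A \emph{pattern} at $b$ is a subset $Y\subset N(b)$. Applying Lemma \ref{lem:faces} to $Y$ gives a face $F=F_b$. The face and the tile $F\setminus Y^+$ are the same for every $X$ with $X\cap N(b)=Y$.

For a neighboring block $b'$, call $Y\cap N(b')$ the \emph{label} of the bond $bb'$. The label determines the seam, whether it is clean, and the sizes of its vertices. To a label we associate the space $V_0^{\otimes m}$ if the seam is clean and consists of $m$ straight segments, and the space $V^{\otimes m}$ if it is not clean and has length $m$. The empty label gives $V_0$. For each of the two bond directions, fix an isometric isomorphism
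\[
J:\ \bigoplus_{\text{labels}}(\text{space of the label})\to V
\]
which is the identity on the summand $V_0$ of the empty label.

Given tensors $A_*,\delta\in V^{\otimes4}$ and a pattern $Y$, contract together
\begin{itemize}
\item a copy of $\delta$ on each cell of $Y\cap F$,
\item a copy of $A_*$ on each cell of $(Y^+\setminus Y)\cap F$,
\item the tile tensor $T(F\setminus Y^+)$.
\end{itemize}
Group the uncontracted legs by seams, place each group in the summand of its label, and apply $J$. Call the result $T_Y(\delta)\in V^{\otimes4}$.

Call $Y$ \emph{vacant} if $Y\cap F=\emptyset$. By F3, all four seams of a vacant pattern are clean, so $Y^+\cap F=\emptyset$. Thus $T_Y$ is a pure tile tensor, which involves neither $\delta$ nor $A_*$. The following definitions are therefore not circular:
\begin{equation}\label{defR}
A_*=\sum_{Y\text{ vacant}}T_Y,\qquad\qquad\cR(A)=\sum_{Y}T_Y(A-A_*).
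\end{equation}
The sums are finite. So $A_*$ is HS, and $\cR$ is a continuous polynomial map on all of $V^{\otimes4}$. At $A=A_*$ only the vacant terms survive, so
\begin{equation}\label{fixed}
\cR(A_*)=A_*.
\end{equation}
If the tensor depends on the cell $x$, we use $\delta_x=A_x-A_*$ on that cell. The new tensor at $b$ then depends only on the old tensors in $N(b)$, and it is affine in each of them.

What has to be proved is that $\cR$ is exact. By Proposition \ref{prop:glue}(b) we have $T_\emptyset=A_0$. The next lemma says that the other terms of $A_*$ matter only near a perturbation.

\begin{lemma}\label{lem:vacant}
Suppose that in some network all cells within distance $3$ of $x$ carry $A_*$. Expand each $A_*$ as in \eqref{defR}. Then every term in which the pattern at $x$ is nonempty vanishes.
\end{lemma}

\pf Regard the $49$ cells as blocks, lifting to the plane if the torus is small. Different labels occupy orthogonal subspaces of $V$. So in a nonzero term the patterns at neighboring blocks agree where their windows $N(b)$ overlap. The blocks whose windows contain a given point form a rectangle. Hence the $49$ patterns are restrictions of a single set $X'$. A point of the pattern at $x$ lies in a block within distance $2$ of $x$. By F1, applied to $X'$, it lies in the face of a block within distance $3$ of $x$. The pattern at that block is then not vacant, which is impossible. \epf

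In particular $Z(A_*,M\times N)=Z(A_0,M\times N)$, so \eqref{ZCFT} follows from \eqref{A0}.

\begin{proposition}\label{prop:exact}
Equation \eqref{exact} holds for all $A\in V^{\otimes4}$ and all $M,N\ge2$. It also holds for site-dependent tensors.
\end{proposition}

\pf Write $A=A_*+\delta$ and expand the left side of \eqref{exact} as a sum over the sets $X$ of cells carrying $\delta$. We view $X$ as a periodic subset of the plane. By Lemma \ref{lem:vacant}, we may replace $A_*$ by $A_0$ outside $X^+$. By Proposition \ref{prop:glue}, these copies of $A_0$ contract to $T(\Omega)$. Here $\Omega$ is the complement of $X^+$ in the torus, and every boundary lattice point of $\Omega$ is a vertex of size $1$.

The tiles $F_b\setminus X^+$ also glue to $\Omega$. They give it the same vertices and sizes, because clean seams do not touch $X^+$. By Proposition \ref{prop:glue} again, the term indexed by $X$ equals the contraction of the tensors $T_{X\cap N(b)}(\delta)$ on the $M\times N$ torus.

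Now expand the right side of \eqref{exact} by choosing a pattern at each block. As in Lemma \ref{lem:vacant}, a choice contributes only if the patterns are the restrictions of one periodic set $X$. So the two expansions agree term by term. \epf

\subsection{Linearization}

Let $K$ be the derivative of $\cR$ at $A_*$. We will also need the response to a single insertion. By F1, the central cell of a block always belongs to the face of that block. So adding a tensor $B$ to $A$ on this cell changes only the new tensor at that block. The change is linear in $B$, and we write it as $D(A)B$. Put $D_*=D(A_*)$.

\begin{proposition}\label{prop:spec}
The operators $K$ and $D_*$ are trace class. Their nonzero eigenvalues, counted with algebraic multiplicity, are $\{L^{2-\Delta}\}$ and $\{L^{-\Delta}\}$, respectively.
\end{proposition}

\pf Only the patterns with $Y\cap F$ equal to a single cell $x$ contribute to $K$. By F3 their seams are clean. So $Y^+\cap F$ is exactly the $7\times7$ square around $x$, and this square does not touch the seams.

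Define $O:V^{\otimes4}\to V_0^{\otimes28}$ as follows: contract a $7\times7$ square with $\delta$ at the center and $A_*$ elsewhere, and project the outer legs onto $V_0$. For the patterns just described, $T_Y(\delta)=I_YO\delta$, where $I_Y$ is contraction with $T(F\setminus Y^+)$ followed by $J$. Both $O$ and $I_Y$ are contractions with a fixed HS tensor, so they are HS operators. Hence $K=\sum_YI_YO$ is trace class.

We next compute $OI_Y$. Regard the $49$ cells in $O$ as blocks, and expand the copies of $A_*$. In a nonzero term the patterns are again restrictions of one set $X'$. The outer legs lie in $V_0$, so their labels are empty. This confines $X'$ to the central $3\times3$ blocks. Every point of $X'$ therefore lies in one of the $49$ faces. All patterns except the central one are vacant, so $X'=Y=\{x\}$.

Thus $OI_Y=0$ unless $Y=\{x\}$. If $Y=\{x\}$, there is exactly one consistent term, and Proposition \ref{prop:glue} identifies it with a tile tensor $G_x$. The tile is a square of side $7L$, with $28$ vertices of size $L$, from which the $7\times7$ square around $x$, with $28$ vertices of size $1$, has been removed. By translation covariance, each class of cells modulo $L\mathbb Z^2$ contains exactly one $x$ which lies in the central face when $X=\{x\}$. So $L^2$ cells $x$ occur, and
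\begin{equation}\label{trK}
\Tr K^n=\sum_{x_1,\dots,x_n}\Tr(G_{x_1}\cdots G_{x_n}).
\end{equation}

We claim that for $n\ge2$ every term equals $\sum_\Delta e^{-t\Delta}$, where $t=n\log L$. Rescale the $n$ tiles and nest them one inside the next. The innermost square is the image of the outermost one under a dilation of ratio $e^{-t}$. Put the origin at the center of this dilation.

Choose a Weyl factor $\sigma$ as in Proposition \ref{prop:glue}(b), which increases by $\log L$ from the outer to the inner boundary of each tile. In the new metric the tiles glue cyclically into the torus $\mathbb T=(\mathbb C\setminus\{0\})/(z\sim e^tz)$. Proposition \ref{prop:glue} gives
\[
\exp\Big(\frac c{24\pi}\int|\nabla\sigma|^2\Big)\Tr(G_{x_1}\cdots G_{x_n})=\cZ(\mathbb T,e^{2\sigma}|dz|^2).
\]
Write $\sigma=-\log|z|+s$, where $s$ is a smooth function on $\mathbb T$. The cross term integrates to zero by periodicity, so $\int|\nabla\sigma|^2=2\pi t+\int|\nabla s|^2$. The metric $|dz/z|^2$ makes $\mathbb T$ the flat $2\pi\times t$ torus. By C2 and C5, the right side equals
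\[
\exp\Big(\frac c{24\pi}\int|\nabla s|^2\Big)\sum_\Delta e^{-t(\Delta-c/12)}.
\]
This proves the claim.

By \eqref{trK}, $\Tr K^n=\sum_\Delta L^{n(2-\Delta)}$ for all $n\ge2$. By Lidskii's theorem, for small $z$,
\[
\sum_{n\ge2}z^n\Tr K^n=\sum_\lambda\frac{(\lambda z)^2}{1-\lambda z},
\]
where $\lambda$ runs over the nonzero eigenvalues. The poles and residues of this meromorphic function determine the eigenvalues and their multiplicities. This proves the statement about $K$. For $D_*$ the argument is the same, with $x$ restricted to the central cell. \epf

\subsection{Main results}

Throughout this subsection we fix a theory satisfying C1--C5, for instance any diagonal unitary rational CFT as in Proposition \ref{prop:voa}, and an odd $L>10^4$. Equations \eqref{A0} and \eqref{fixed}, Lemma \ref{lem:vacant} and Propositions \ref{prop:exact} and \ref{prop:spec} give our first result.

\begin{theorem}\label{thm1}
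There are a real Hilbert-Schmidt tensor $A_*$ and a local, continuous polynomial map $\cR:V^{\otimes4}\to V^{\otimes4}$ with the following properties.
\begin{enumerate}
\item $Z(A,LM\times LN)=Z(\cR(A),M\times N)$ for every $A$ and all $M,N\ge2$.
\item $\cR(A_*)=A_*$, and $Z(A_*,M\times N)=Z_{\rm CFT}(N/M)$ for all $M,N\ge2$.
\item The derivative of $\cR$ at $A_*$ is trace class. Its nonzero eigenvalues, with algebraic multiplicities, are exactly the numbers $L^{2-\Delta}$.
\end{enumerate}
\end{theorem}

So there are finitely many relevant and marginal directions, and all the others are contracted. The eigenvalue $L^2$ corresponds to the normalization of $A$, which we have not divided out. The two components of the stress tensor contribute eigenvalues $1$, as anticipated in \cite{EKR1}.

Our second result produces lattice models. Fix an orthonormal basis of $V$. A tensor has \emph{bond dimension} $\chi$ if it is supported on the first $\chi$ basis vectors on each leg. Such a tensor defines a vertex model with $\chi$ states per bond. For a cell $x$ of the $M\times N$ torus, let $x^{(n)}$ be the central cell of the corresponding $L^n\times L^n$ square in the $L^nM\times L^nN$ torus. We write $Z(\,\cdot\mid B\text{ at }x)$ when the tensor at $x$ is replaced by $B$.

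\begin{theorem}\label{thm2}
Let $\Phi_1,\dots,\Phi_m$, $m\ge0$, be eigenvectors of $D_*$ with eigenvalues $L^{-\Delta_1},\dots,L^{-\Delta_m}$. For every sufficiently large $\chi$ there are real tensors $A,B_1,\dots,B_m$ of bond dimension $\chi$ such that $\cR^n(A)\to A_*$ in HS norm. For all $M,N\ge2$,
\begin{equation}\label{lim1}
Z(A,L^nM\times L^nN)\to Z_{\rm CFT}(N/M).
\end{equation}
Moreover, for any distinct cells $x_1,\dots,x_p$ and any indices $i_1,\dots,i_p$,
\begin{multline}\label{lim2}
L^{n(\Delta_{i_1}+\dots+\Delta_{i_p})}\,Z\big(A,L^nM\times L^nN\mid B_{i_1}\text{ at }x_1^{(n)},\dots,B_{i_p}\text{ at }x_p^{(n)}\big)\\
\to Z\big(A_*,M\times N\mid\Phi_{i_1}\text{ at }x_1,\dots,\Phi_{i_p}\text{ at }x_p\big).
\end{multline}
All these limits are approached exponentially fast in $n$.
\end{theorem}

\pf Consider the polynomial map
\[
\Psi(A,B_1,\dots,B_m)=\big(\cR(A),\,L^{\Delta_1}D(A)B_1,\dots,L^{\Delta_m}D(A)B_m\big).
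\]
It has the fixed point $y_*=(A_*,\Phi_1,\dots,\Phi_m)$. Its derivative there is block triangular, with compact diagonal blocks $K$ and $\bigoplus_iL^{\Delta_i}D_*$. So the square of the derivative is compact. Choose $0<\vartheta<1$ such that the spectrum misses the circle $|z|=\vartheta$. Let $P_s$ and $P_u$ be the spectral projections for the inside and the outside of this circle. The range of $P_u$ is finite-dimensional.

We use the strong stable manifold theorem for smooth maps of a Banach space \cite{HPS}, which does not require invertibility. It gives a $C^1$ function $h$, from a neighborhood of $0$ in the range of $P_s$ to the range of $P_u$, with $h(0)=0$ and the following property. If $y$ is close to $y_*$ and
\[
f(y):=P_u(y-y_*)-h\big(P_s(y-y_*)\big)=0,
\]
then $\|\Psi^n(y)-y_*\|=O(\vartheta^n)$.

Let $Q_\chi$ truncate all $m+1$ tensors to bond dimension $\chi$, and let $\mathcal U$ be a small closed ball about $0$ in the range of $P_u$. As $\chi\to\infty$, $Q_\chi$ tends to the identity uniformly on the compact set $y_*+\mathcal U$. Hence
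\[
f(Q_\chi(y_*+u))\to f(y_*+u)=u\quad\text{uniformly in }u\in\mathcal U.
\]
For large $\chi$, the continuous map $u\mapsto u-f(Q_\chi(y_*+u))$ therefore sends $\mathcal U$ into itself. By Brouwer's theorem it has a fixed point $u$. Then $y=(A,B_1,\dots,B_m):=Q_\chi(y_*+u)$ has bond dimension $\chi$ and satisfies $f(y)=0$.

Apply Proposition \ref{prop:exact} $n$ times, with $A+s_jB_{i_j}$ on the cell $x_j^{(n)}$, and take the coefficient of $s_1\cdots s_p$. This shows that the left side of \eqref{lim2} is the right side with $y_*$ replaced by $\Psi^n(y)$. The contraction of a fixed finite network is a continuous polynomial in its tensors, so \eqref{lim2} follows. Equation \eqref{lim1} is the case $p=0$. \epf

\begin{remark}
The right side of \eqref{lim2} is an unnormalized correlation function of the CFT. Indeed, suppose that $M,N\ge8$ and that the $x_j$ are at mutual distance at least $8$. This can always be arranged by undoing one RG step. By Lemma \ref{lem:vacant} and Proposition \ref{prop:glue}, the right side is then the continuum amplitude of the torus with a square removed around each $x_j$ and the state $O\Phi_{i_j}$ inserted there. This state is an eigenvector, with eigenvalue $L^{-\Delta_{i_j}}$, of the amplitude of a concentric annulus of ratio $L$. That is the definition of a scaling field in radial quantization.
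\end{remark}

\begin{remark}
The finite-size spectrum converges too. Let $\mathsf T_n$ be the row transfer matrix of $A$ for width $L^nM$. By \eqref{exact}, the matrix $\mathsf T_n^{L^n}$ and the transfer matrix of $\cR^n(A)$ for width $M$ have the same traces of $N$th powers for all $N\ge2$. So they have the same nonzero eigenvalues. The second operator converges in HS norm. Hence these eigenvalues converge to $e^{-2\pi(\Delta-c/12)/M}$, with the correct multiplicities.
\end{remark}

\section{Conclusions}\label{sec:concl}

We have shown that the framework of \cite{KR1}, namely exact maps on Hilbert-Schmidt tensors, contains critical fixed points for all diagonal unitary rational CFTs. The picture expected from Wilson's theory holds at each of them. There are finitely many non-contracting directions, the eigenvalues are given by the scaling dimensions, and all tensors on a manifold of finite codimension share one scaling limit. Several questions remain.

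The lattice models of Theorem \ref{thm2} are obtained by tuning finitely many parameters. We have no explicit value of $\chi$. The weights are real, but we have not shown that they can be taken nonnegative or reflection positive. We also prove convergence only along the sizes $L^nM\times L^nN$.

We have not shown that a lattice model given in advance, such as the nearest-neighbor three-state Potts model, flows to $A_*$. Our map is adapted to its fixed point, so one would first need other exact steps to bring the model near $A_*$. A computer-assisted argument of the kind proposed in \cite{KR1,EKR3} may be useful there. Our scale factor $L$ is also far too large for numerical work, and we made no attempt to reduce it.

Finally, we have no result in three dimensions. Section \ref{sec:main} uses rationality only through C1--C5, so it applies to any irrational theory for which these can be verified. In three dimensions, however, one must cut along the edges of a cube as well as at its corners. This calls for an analogue of \eqref{idea} for thin tubes.

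\appendix

\section{Amplitudes from a vertex operator algebra}\label{app:voa}

Let $\VV$ be a simple unitary vertex operator algebra of CFT type, with central charge $c>0$ and conformal vector $\omega$. Assume that it is rational and $C_2$-cofinite. Let $W_0=\VV,W_1,\dots$ be its irreducible modules, let $W_i'$ be their duals, and assume that the lowest weights satisfy $h_i>0$ for $i\ne0$. By a \emph{diagonal unitary rational CFT} we mean the theory with state space $\bigoplus_iW_i\otimes W_i'$ for such a $\VV$. Examples of $\VV$ are the unitary Virasoro minimal models, the affine algebras at positive integer level, the even positive definite lattice algebras and the moonshine module \cite{DL}, as well as the $\mathbb Z_3$ parafermion algebra of the three-state Potts theory.

\begin{proposition}\label{prop:voa}
For every such $\VV$ there are amplitudes satisfying C1--C5, in which the dimensions $\Delta$ are the eigenvalues of $L_0\otimes1+1\otimes L_0$ on $\bigoplus_iW_i\otimes W_i'$.
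\end{proposition}

The underlying theory is well known. It is Cardy's, with the vacuum boundary condition on the walls \cite{Cardy,FRS,Kong}. We give a derivation because we need it in the analytic form C1--C5.

\subsection{Facts on conformal blocks}

We use the following published results. A \emph{conformal block} is associated with a compact Riemann surface with marked points, local coordinates, and a module at each marked point.
\begin{itemize}
\item {\bf B1} \cite{FBZ,DGT,Gui2}. The spaces of conformal blocks are finite-dimensional and form holomorphic vector bundles in families. Every conformal block extends uniquely to additional insertions of vectors of $\VV$, holomorphically in their positions. On a sphere carrying $W_i$, $W_j'$ and any number of copies of $\VV$, the space has dimension $\delta_{ij}$.
\item {\bf B2 (sewing)} \cite[Secs.~11 and 13]{Gui1}, \cite{Gui2}. Suppose that pairs of points carry dual modules and have disjoint coordinate discs $|z|<r$, $|z'|<r'$ containing no other marked points. Contract each pair with $q^{L_0}$ inserted. The resulting series converges absolutely for $0<|q|<rr'$, jointly in all pairs and locally uniformly in holomorphic families. Its sum is a conformal block on the surface sewn by $zz'=q$. Sewing commutes with adding insertions.
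\item {\bf B3 (factorization)} \cite{DGT}, \cite[Sec.~12]{Gui1}. Summed over the irreducible modules at the sewn points, sewing is an isomorphism onto the space of conformal blocks of the sewn surface.
\item {\bf B4} \cite{Zhu,Huang2}. The trace functions $\chi_i$ of the $W_i$, with insertions, form a basis of conformal blocks on a torus. Exchanging the two cycles transforms them by a symmetric matrix $S$. The matrix $S^2$ is the permutation $W_i\mapsto W_i'$, and $S_{0i}\ne0$ for all $i$.
\end{itemize}
Unitarity means that $\VV$ has a real form, containing the vacuum and $\omega$, on which the normalized invariant bilinear form is positive definite \cite{DL}. We let $\cH$ be its completion. Sewing two copies of $\VV$ at $q=1$ is then contraction in an orthonormal basis of $\cH$.

\subsection{Discs and the Ward identity}

Call a metric on $\Sigma$ \emph{standard} if it equals $dx^2+dy^2$ in the charts $(x,y)$ of the cuts and doubles smoothly across the walls. Every metric is conformal to a standard one. Take the orientation double of $\Sigma$, glued along the walls. Each cut becomes a circle. Near it there is a unique holomorphic coordinate $z$ with $|z|=e^y$ and with $z>0$ on $x=0$. Fill in the disc $|z|\le1$ with a fixed rotationally symmetric metric, equal to $|dz/z|^2$ near the edge. We call this disc a \emph{cap}. The result is a closed surface $\widehat\Sigma$ with a reflection symmetry, and with a marked point $z=0$ for each cut.

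For a metric $e^{2\sigma}g_0$ on the sphere, with $g_0$ round of curvature $1$, put
\[
\mathcal F=\frac1{24\pi}\int(|\nabla\sigma|^2+2\sigma)\,dA_{g_0}.
\]
By M\"obius invariance this does not depend on the choice of $g_0$. Let $\mathcal F_0$ be its value for the sphere $\mathbb S$ made of two caps. If $\Sigma$ is a disc with $n$ cuts and a standard metric, then $\widehat\Sigma$ is a sphere, and we define
\begin{equation}\label{disc}
\cZ(\Sigma)(v_1,\dots,v_n)=\exp\Big(\frac c2\Big[\mathcal F(\widehat\Sigma)-\frac n2\mathcal F_0\Big]\Big)\,\langle v_1\cdots v_n\rangle_{\widehat\Sigma}.
\end{equation}
The correlator is normalized to be $1$ on vacuum vectors. It is real on the real form, because the marked points and coordinates are real. It is HS: apply B2 to two copies of $\widehat\Sigma$ sewn at all the points, noting that the coordinates extend beyond the unit discs. Formula \eqref{disc} satisfies C2 among standard metrics, and we use C2 to extend it to all metrics.

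By an \emph{analytic family} we mean a family of reflection-symmetric metrics on $\widehat\Sigma$ which depends real-analytically on parameters and is constant on the caps and near all insertions. By the Ahlfors-Bers theorem \cite{AB} the complex structures extend to a holomorphic family, so B2 applies. Write a first-order variation locally as $e^{2\phi+2s\nu}|dz+s\mu\,d\bar z|^2$, and let $v$ stand for any collection of insertions. Then
\begin{equation}\label{ward}
\frac d{ds}\cZ(v)=\frac c{24\pi}\cZ(v)\int_{\widehat\Sigma}K_g\nu\,dA-\frac1\pi\int_{\widehat\Sigma}\mu\Big[\cZ(\omega(z)v)-\frac c6\big(\partial^2\phi-(\partial\phi)^2\big)\cZ(v)\Big]d^2z.
\end{equation}
The bracket is a quadratic differential, since the Schwarzian terms cancel.

To prove \eqref{ward} for a disc, take a global coordinate $w_s$ on $\widehat\Sigma$. By linearity we may assume that the variation vanishes near its pole. Put $\xi=\dot w$, so that $\bar\partial\xi=\mu$. By the change of coordinate formula \cite{Huang1}, the correlator varies by the sum of the residues of $\xi(w)\langle\omega(w)v\rangle\,dw$ at the insertions. By Stokes' theorem this sum is $-\frac1\pi\int\mu\langle\omega(w)v\rangle\,d^2w$. Next, at fixed $w$ we have $\dot\phi=\nu-2\operatorname{Re}(\xi\partial\phi+\frac12\partial\xi)$. Substitute this into $\dot{\mathcal F}=\frac1{12\pi}\int K_g\dot\phi\,dA$ and integrate by parts:
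\[
\dot{\mathcal F}=\frac1{12\pi}\int K_g\nu\,dA+\frac1{3\pi}\operatorname{Re}\int\mu\big(\partial^2\phi-(\partial\phi)^2\big)\,d^2w.
\]
The last integral is real by symmetry. This gives \eqref{ward}.

Now glue two discs along one cut, obtaining a disc $\Sigma$. We claim that the contraction of their amplitudes is $\cZ(\Sigma)$. By B1 and B2 the two are proportional, so we may compare them with the vacuum at all other points. The doubled cut divides $\widehat\Sigma$ into two halves. Deform one half to a cap, through an analytic family which is constant near the doubled cut. Both quantities satisfy \eqref{ward}, the contraction by B2. Since the space of conformal blocks is one-dimensional, their ratio is constant. At the end of the deformation the first amplitude is $e^{c\mathcal F_0/4}$ times the vacuum functional, apart from the factors $e^{-c\mathcal F_0/4}$ of the other cuts, which are common to both sides. By \eqref{disc} the ratio is $1$.

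\subsection{Surfaces with walls}

Suppose that every component of $\Sigma$ has a wall. Choose disjoint analytic arcs, ending orthogonally on walls and equipped with charts, which cut $\Sigma$ into discs. Define $\cZ(\Sigma)$ by contracting the disc amplitudes. By B2 this is a conformal block on $\widehat\Sigma$. By the previous paragraph it does not change when an arc is added.

Any two such systems of arcs are related by adding and removing arcs. Indeed, an arc can be isotoped, or its chart changed, by repeatedly adding a parallel copy and removing the original. Up to isotopy, every system extends to a triangulation, and triangulations are connected by flips \cite{Hatcher}. So $\cZ(\Sigma)$ is well defined. It is HS, since we can choose a system in which no disc borders itself. Property C1 holds by construction. Property C2 holds because the boundary terms on the two sides of an arc cancel.

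The Ward identity \eqref{ward} holds for these surfaces too. If the family is constant near the arcs, it follows from the disc case and B2. A general analytic family can locally be brought to this form by diffeomorphisms and Weyl factors, by solving the Beltrami equation near the doubled arcs. Both operations preserve \eqref{ward}: the identities required are local in the variation, and we have checked them on the sphere.

\subsection{Long necks, closed surfaces and small holes}

Let $\Sigma_t$ have a wall in each component, and let it contain disjoint \emph{necks}, that is, flat cylinders of circumference $2\pi$ and lengths $t_1,\dots,t_m$. Let $\Sigma_\infty$ be obtained by replacing each neck by two caps. Each neck occurs twice in $\widehat\Sigma_t$. So $\widehat\Sigma_t$ is obtained from $\widehat\Sigma_\infty$ by sewing $2m$ pairs of points, with $q=e^{-t_j}$. We claim that
\begin{equation}\label{neck}
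\cZ(\Sigma_t)=\sum_{\bf i}\big(\text{sewing of }\varphi_{\bf i}\text{ with }e^{-t_j(L_0-c/24)}\text{ in both copies of neck }j\big).
\end{equation}
Here ${\bf i}$ lists the modules in the $2m$ copies, and the conformal blocks $\varphi_{\bf i}$ do not depend on $t$.

By B3 there are unique $\varphi_{\bf i}$ for which this holds at one value $t^0$. To stretch a neck, use the metric $(1+sh(y))^2dy^2+dx^2$, where $h\ge0$ is a bump function with $\int h\,dy=1$. In the coordinate $y+ix$ this gives $\mu=h/2$. So by \eqref{ward}, $\partial/\partial t_j$ inserts $-(L_0-c/24)$ in each copy of neck $j$, in the form of a contour integral of $\omega$. The same is true for the right side of \eqref{neck}. The contours can be moved off the support of $h$, so the argument can be iterated. Thus all derivatives of the two sides agree at $t^0$. Both sides are real-analytic, which proves \eqref{neck}.

Since $h_i>0$ for $i\ne0$, only the vacuum vectors survive in \eqref{neck} for long necks. Hence $e^{-c\sum t_j/12}\cZ(\Sigma_t)$ converges as the $t_j\to\infty$, jointly or in any order, to a conformal block on $\widehat\Sigma_\infty$. By B2 and B3, the $\varphi_{\bf i}$ are analytic in any further parameters, and the convergence is locally uniform in their complexifications. So the limit is analytic and satisfies \eqref{ward}. We now show that, for a constant $\kappa>0$,
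\begin{equation}\label{pinch}
e^{-c\sum t_j/12}\,\cZ(\Sigma_t)\to\kappa^m\cZ(\Sigma_\infty).
\end{equation}

First let $\Sigma_t$ be an annulus with one neck around it and one cut on each boundary circle. Then $\widehat\Sigma_\infty$ consists of two spheres, so \eqref{pinch} holds with some $\kappa$ by B1. By \eqref{ward}, $\kappa$ does not depend on the shape of the annulus. The convergence is in norm. Indeed, the inner product of the normalized amplitudes at $t$ and $t'$ is the normalized amplitude of a surface with two necks, so it has a limit as $t,t'\to\infty$.

If every component of $\Sigma_\infty$ has a wall, each neck can be enclosed in such an annulus, by joining its two ends to walls along thin strips. Then \eqref{pinch} follows from C1, one neck at a time. To see that $\kappa>0$, take the flat cylinder of length $t$ with two walls. Cutting it lengthwise and using B4 gives the amplitude
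\[
\Tr_{\VV}e^{-(2\pi^2/t)(L_0-c/24)}\sim S_{00}\,e^{ct/12}.
\]
The left side is positive and $S_{00}\ne0$, so $S_{00}>0$. Discs without cuts have positive amplitude by \eqref{disc}. Hence $\kappa>0$.

Now let $\Sigma$ be closed and connected. Use a Weyl factor to make a small disc in $\Sigma$ a cap. Replace this cap by a neck leading to a fixed disc with a wall, and \emph{define} $\cZ(\Sigma)$ by \eqref{pinch} and C2. Two disjoint choices of the small disc give the same answer: attach necks at both, and take the two limits in either order. Hence all choices agree, and C2 holds. Extend $\cZ$ multiplicatively over components. Then \eqref{pinch} holds for all surfaces. To see this, attach an auxiliary neck to every component of $\Sigma_\infty$ and exchange the order of the limits.

To prove C3, apply the Weyl factor $\sigma=-\log|z-p|$ near a hole of radius $r$, cut off at a fixed distance from $p$. It turns the hole into a neck of length $\log(1/r)+{\rm const}$ which ends on a wall. By C2 it multiplies the amplitude by a constant times $r^{c/12}$. By \eqref{pinch} and C2, the new amplitude is asymptotic to a positive constant times $r^{-c/12}\cZ(\Sigma)$. All these operations take place in a flat disc about $p$, so the constants do not depend on $\Sigma$. Since \eqref{pinch} is a joint limit, C3 follows for any number of holes.

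We have seen that $\cZ$ is analytic in analytic families. Every metric near a given one is obtained from a member of a finite-dimensional analytic family by a diffeomorphism and a Weyl factor, all depending continuously on the metric \cite{EE,ES}. Together with C2, this gives C4.

\subsection{The torus}

Let $\Sigma$ be the flat $2\pi\times t$ torus. Its double consists of two tori, so $\cZ(\Sigma)$, with insertions, is a bilinear combination of trace functions. Attach the auxiliary neck and disc. Cut the resulting surface along an arc which starts on the wall, goes once around the circumference, and returns to the wall. This leaves an annulus containing a neck of $\Sigma$. Pinching the two copies of that neck in its double gives two spheres. By B1, the module in one copy determines the module in the other. This property survives sewing the arc and taking the auxiliary limit. With \eqref{neck} we get
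\[
\cZ(\Sigma)=\sum_im_i\,\chi_i\otimes\chi_{\pi(i)},
\]
where the $m_i$ do not depend on $t$. Here $\pi$ is the identity or the duality permutation, depending on orientation conventions.

The same argument applies to the other cycle, with coefficients $m'_j$ and a permutation $\pi'$. By B4,
\[
m_i\,\delta_{\pi(i)l}=\sum_jm'_j\,S_{ji}\,S_{\pi'(j)l}.
\]
Multiply by $(S^{-1})_{i0}$ and sum over $i$. By B4 we have $(S^{-1})_{i0}=S_{0i}=S_{0\pi(i)}\ne0$. We obtain $m_i=m'_0$ for all $i$.

It remains to find this common value. By \eqref{pinch},
\[
m_0=\lim_{t\to\infty}e^{-ct/12}\cZ(\Sigma)=\kappa\cZ(\mathbb S).
\]
Now take a disc $P_t$ without cuts, in which a neck of length $t$ ends in a cap. Since $L_0$ annihilates the vacuum, \eqref{ward} gives $\cZ(P_t)=e^{ct/12}\cZ(P_0)$. Pinching this neck gives $\cZ(P_0)=\kappa\cZ(P_0)\cZ(\mathbb S)$, so $\kappa\cZ(\mathbb S)=1$. Hence all $m_i=1$. Dual modules have equal characters, so C5 follows. This completes the proof of Proposition \ref{prop:voa}. \epf

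\section{Prior literature}\label{app:prior}

\subsection{Numerical and rigorous tensor RG}

Tensor RG originates with Levin and Nave \cite{LN}. Algorithms which remove short-range correlations \cite{GW,EV} produce approximate critical fixed points. Scaling dimensions were extracted from linearized maps in \cite{LXK,EKR1}. Our $D_*$ is an exact version of the lattice dilatation operator studied numerically in \cite{EKR2}.

The rigorous results known to us concern the high-temperature fixed point \cite{KR1,Ebel,EKR3} and the low-temperature one \cite{KR2}. From \cite{KR1} we take the Hilbert-Schmidt setting, the device of giving each diagram its own orthogonal summand of the bond space, and the device of moving small factors between neighboring tensors.

\subsection{Tensors from CFT}

The use of boundary conditions on small holes to factorize a CFT is due to Hung and Wong \cite{HW}. Brehm and Runkel \cite{BR1,BR2} built lattice models from surfaces with holes. The authors of \cite{Chen,CCGH} proposed open-string amplitudes as fixed-point tensors for rational CFTs, and this was recently extended to the compact boson \cite{CBG} and to fermionic theories \cite{CLCH}. A related proposal appears in \cite{UY}.

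In the constructions with holes, the coarse-graining identity and the CFT partition function are recovered in the limit of vanishing hole radius. The component $k=0$ of our tensor \eqref{tile} is of their type. The components with $k\ne0$ cancel the holes exactly, at finite radius and finite norm. To our knowledge this cancellation, the map \eqref{defR} and Theorems \ref{thm1} and \ref{thm2} are new.

Assumptions C1--C5 are a variant of Segal's axioms \cite{Segal}, and Lemma \ref{lem:CS} is a reflection positivity estimate of a familiar kind. The genus-zero gluing in Appendix \ref{app:voa} is a real form of Huang's theorem \cite{Huang1}.

\subsection{CFTs as scaling limits}

Conformally invariant scaling limits have been proved for particular lattice models, for example the Ising model \cite{CHI} and the six-vertex model in a range of parameters \cite{DKLM}. Theorem \ref{thm2} does not imply those results. It addresses the converse question, whether a given CFT is the limit of some lattice model with finitely many local states. A Hamiltonian version of that question is discussed in \cite{ZW}. The truncated models of \cite{BR1,BR2} recover the CFT when the truncation is removed and the holes are then shrunk. In Theorem \ref{thm2} the tensor is fixed, and only the size of the lattice grows.

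\end{document}
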